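\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,geometry}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\avol}{\widehat{\vol}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\title[Uniqueness of exceptional points on $X_0(N)^*$]{Hecke curves, N\'eron--Tate heights and the uniqueness of exceptional points on $X_0(N)^*$}
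\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Elkies conjectured that for large $N$ every rational point on $X_0(N)^*$ is a cusp or a CM point. For squarefree levels with boundedly many prime factors, this follows from the recently announced solution of Serre's uniformity problem. We treat the remaining levels, where the elliptic curves involved have unbounded degree. We prove unconditionally that $X_0(N)^*$ has at most one other rational point once the number of prime factors of $N$ exceeds an absolute constant. Together with the announced result, this gives Elkies' conjecture up to one point for every large squarefree level, and an absolute bound for $\#X_0(N)^*(\Q)$ in genus at least two. The proof compares points on an auxiliary curve of much smaller level, on which the N\'eron--Tate pairing of two points of large height is determined, for almost every eigenform, by the isogenies between them.
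\end{abstract}
\maketitle

\section{Introduction}
Let $N$ be squarefree, let $\omega(N)$ be its number of prime factors, and let $X_0(N)^*=X_0(N)/W_N$ be the full Atkin--Lehner quotient. Its rational points classify $\Q$-curves, and Elkies \cite{Elk} conjectured that for large $N$ they are all cusps or CM points. Quadratic Chabauty tests this one level at a time, and Ad\v{z}aga, Derickx and Keller \cite{ADK} have removed the local obstacles to running it. Our subject is what can be proved for all large levels at once.

\begin{definition}
A point of $X_0(N)^*(\Qb)$ is \emph{exceptional} if it is neither a cusp nor a CM point. Two exceptional points, possibly of different levels, are \emph{isogenous} if their elliptic curves are. An exceptional point is \emph{primitive} if it is not isogenous to any other of its Galois conjugates.
\end{definition}

Exceptional rational points are primitive. More generally, every non-CM isogeny class with field of moduli $K$ contains a $K$-rational, hence primitive, point of some squarefree level \cite{Elk}. Our first result is unconditional.

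\begin{theorem}\label{thm:main1}
There is an absolute constant $\omega_0$ such that, for every squarefree $N$ with $\omega(N)\geq\omega_0$, the curve $X_0(N)^*$ has at most one exceptional rational point.
\end{theorem}

The levels with few prime factors are governed by the following case of Serre's uniformity problem.
\begin{itemize}
\item[(U)] \emph{For every $d$ there is a $P(d)$ such that no non-CM elliptic curve over a number field of degree at most $d$ has a rational isogeny of prime degree greater than $P(d)$.}
\end{itemize}
Alp\"oge and a collaborator have announced (U) with $P(d)=O(d^4)$, see \cite[\S1.4]{Tur}. It also follows from the Bombieri--Lang conjecture \cite[Corollary~1.5]{Tur}, a proof of which is announced in \cite{OAI}. According to \cite[\S1]{BMV}, the Lean formalisations of both announcements have been independently validated. Since they are so recent, we keep (U) as a named hypothesis.

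A rational point of $X_0(N)^*$ lifts to a point of degree at most $2^{\omega(N)}$ on $X_0(N)$. So (U) gives Elkies' conjecture when $\omega(N)$ is bounded. In general, however, even $P(d)=O(d^4)$ only bounds the prime factors of $N$ by $O(16^{\omega(N)})$. This says nothing when, for instance, $N$ is the product of the first $k$ primes. Theorem~\ref{thm:main1} covers the levels that are left.

\begin{theorem}\label{thm:main2}
Assume \textup{(U)}, and let $N$ range over the squarefree integers.
\begin{enumerate}
\item For all sufficiently large $N$, the curve $X_0(N)^*$ has at most one exceptional rational point.
\item The number of rational points on the curves $X_0(N)^*$ of genus at least two is bounded by an absolute constant.
\item For every $\eps>0$, the number of $N\leq T$ for which $X_0(N)^*$ has an exceptional rational point is $O_\eps(T^\eps)$.
\end{enumerate}
\end{theorem}

We do not prove Elkies' conjecture itself: one possible point remains at each level of a very sparse set. Both theorems come from the following unconditional statement, which compares different levels and different number fields.

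\begin{theorem}\label{thm:main3}
There is an absolute constant $c$ with the following property. Let $N,N'$ be squarefree with at most $k$ prime factors each. Let $x\in X_0(N)^*(\Qb)$ and $y\in X_0(N')^*(\Qb)$ be primitive points of degree at most $\delta$. Suppose that $N$ and $N'$ have a common divisor $M>1$ with
\[ (2^k\delta)^c\leq M\leq\min(N,N')^{1/c}. \]
Then $N=N'$, and $x$ and $y$ are Galois conjugate.
\end{theorem}

\subsection{Structure of the proof of Theorem \ref{thm:main3}}
We forget most of the level and work on $X=X_0(M)^*$, of genus $g$. There $x$ and $y$ become rational divisors. Their degrees are at most $2^k\delta$, a small power of $M$. By the isogeny estimate for the \emph{full} levels $N$ and $N'$, their points have height at least a large power of $M$.

The Hecke algebra splits the N\'eron--Tate pairing on the Jacobian of $X$ into $g$ pairings, one for each eigenform $f$. The main step, Theorem~\ref{thm:pairing}, computes these for two points of large height, with a relative error $O(g^{-1/2})$ on average over $f$. In particular, the $f$-components of non-isogenous points are nearly orthogonal for almost all $f$. This is a version of Vojta's inequality in which the diagonal is replaced by an element of the Hecke algebra adapted to the two points. It needs no gap between their heights, because we can classify the curves on $X\times X$ on which the relevant divisor may be negative.

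It follows that the $f$-components of our two divisors are linearly independent for all but $O(36^k\delta^2\sqrt M)$ newforms $f$. But for at least $M^{1-o(1)}$ newforms the $f$-part of the Mordell--Weil group has rank one, which is a contradiction.

\subsection{Overview of the paper}
Section~\ref{sec:background} fixes notation and states the results we quote. In Section~\ref{sec:nef} we bound the height attached to a nef class from below, uniformly in the modular curve. Section~\ref{sec:hecke} classifies correspondences of small degree, and Section~\ref{sec:pairing} combines these two results. Section~\ref{sec:rank} counts newforms of rank one. The main theorems are proved in Section~\ref{sec:proof}. The appendix contains a uniform form of Mumford's inequality.

\subsection{Future work}
The argument needs two points of small degree and large height on $X_0(M)^*$. To remove the last exception one would like to take a Heegner point as the second one, but Heegner points of small degree have far too small a height for Theorem~\ref{thm:pairing}.

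\subsection{Relation to other work}
For the known exceptional points see \cite{AHS}, and for non-squarefree levels see \cite{HKL}. Dogra and Le Fourn \cite{DL} used rank one quotients in quadratic Chabauty, and obtained a bound polynomial in $N$ for $\#X_0(N)^*(\Q)$ at prime level. Playing heights against isogeny estimates is the strategy of Bilu and Parent \cite{BP}. Parent \cite{Par} used Mumford's inequality on $X_0(p)^2$ and, under Brumer's conjecture, rank zero quotients to bound the heights of quadratic points not coming from $X_0(p)^*(\Q)$.

Section~\ref{sec:nef} is a variant of Vojta's method \cite{Voj}. The use of the arithmetic Siu inequality in that method is due to Yuan, see \cite{YYZ}, which gives the explicit Vojta inequality for general curves. In Section~\ref{sec:hecke}, the use of gonality to show that a correspondence commutes with a Hecke operator is borrowed from work on automorphisms of modular curves such as \cite{BH}. That measure-preserving correspondences are modular is a theorem of Clozel and Ullmo \cite{CU}; we include a proof of the case we need.

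\section{Background}\label{sec:background}
Implied constants, including those in exponents such as $M^{O(1)}$, are absolute, except that they may depend on $\eps$ where it appears.

\subsection{Moduli interpretation and Hecke curves}
The curves isogenous to a non-CM elliptic curve over $\Qb$ are the vertices of a restricted product of $(p+1)$-regular trees $\mathcal T_p$. A \emph{face} of $\mathcal T_p$ is a vertex or an unoriented edge, and the distance between two faces is that between their midpoints. An exceptional point of $X_0(N)^*$ is the same as a cube $\prod_pF_p$, where $F_p$ is an edge for $p\mid N$ and a vertex for $p\nmid N$, see \cite{Elk}.

\begin{setup}\label{setup}
Let $M$ be squarefree and such that $X=X_0(M)^*$ has genus $g\geq2$. Let $J$ be its Jacobian and $\pi\colon X_0(M)\to X$ the quotient map. Put $\iota=\prod_{p\mid M}(p+1)/2$, so that $g-1\leq\iota/12$ and $g\leq M$. Let $\cF$ be the set of the $g$ systems of Hecke eigenvalues occurring in $H^0(X,\Omega^1)$.
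\end{setup}

By \cite[Lemma~4.11]{ADK} and \cite{Rib}, we have $\End(J_{\Qb})\otimes\R=\R^{\cF}$, with trivial Rosati involution. We write $e_f$ for the idempotent attached to $f$. We put $(Z,Z')=\sum_fZ(f)Z'(f)$ and $\|Z\|_2^2=(Z,Z)$.

For $n=\prod p^{n_p}$, the \emph{Hecke curve} $C_n\subset X\times X$ is the closure of the set of pairs of isogenous cubes with $\dist(F_p,F'_p)=n_p$ for all $p$. These curves are exactly the images of the graphs of the elements of $\mathrm{GL}_2^+(\Q)$ acting on the upper half plane. Both projections of $C_n$ have the same degree $D_n\geq n$, and $D_2\leq4$. Let $c_n$ be the endomorphism of $J$ induced by $C_n$, and put $\phi_f(n)=c_n(f)/D_n$. This is multiplicative in $n$.

Let $f\in\cF$ be a newform of level $M$. For $p\mid M$ we have $|\phi_f(p^l)|=p^{-l}$, because $a_p(f)=-1$. For $p\nmid M$, the function $\phi_f(p^{\dist(v,v')})$ is a spherical function on $\mathcal T_p$. Since $|a_p(f)|\leq2\sqrt p$, it is a positive semi-definite kernel, and
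\begin{equation}\label{eq:spherical}
\phi_f(p)=\frac{a_p(f)}{p+1}\geq-\frac{2\sqrt2}3,\qquad|\phi_f(p^l)|\leq(l+1)p^{-l/2}.
\end{equation}

\subsection{Adelic line bundles}
We use adelic line bundles in the sense of \cite{Zha}, written additively and with real coefficients. Heights, intersection numbers, volumes and sums over places are normalised so as not to depend on the ground field. We write $\bar U(t)$ for $\bar U$ with its archimedean metrics rescaled so that all heights increase by $t$.

\begin{theorem}\label{thm:volumes}
The following hold for adelic $\Q$-line bundles on a projective surface over a number field.
\begin{enumerate}
\item If $\bar S$ and $\bar R$ are nef, then $\avol(\bar S-\bar R)\geq\bar S^3-3\bar S^2\bar R$.
\item Let $U$ be ample. Let $U^t_m\subseteq H^0(mU)$ be spanned by the sections of sup norm at most $1$ at the finite places and at most $e^{-mt}$ at the infinite ones. Then $\avol(\bar U)=3\int_0^\infty\vol(U^t_\bullet)\,dt$.
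\end{enumerate}
\end{theorem}
\begin{proof}
See \cite[Theorem~2.2]{Yua}, which extends to adelic metrics by approximation, and \cite[\S2]{BC}.
\end{proof}

We also use a standard property of canonically metrised line bundles on abelian varieties. At a finite place, the pull-back of such a bundle to an open polydisc has a frame of constant norm. Indeed, by Raynaud uniformisation the polydisc maps into a translate of the formal group, where the metric is a constant multiple of a model metric, see \cite{Gub}.

\subsection{Heights on modular curves}\label{subsec:heights}
Let $Y/\Qb$ be the modular curve of a congruence subgroup of $\mathrm{SL}_2(\Z)$, of genus $g_Y\geq2$. Let $\mu$ be the degree of $j\colon Y\to\mathbb P^1$, so that $2g_Y\leq\mu$. Write $h(u)$ for the Weil height of $j(u)$. Put $\bar\xi=\mu^{-1}j^*\mathcal O(1)$, with the metrics defining the Weil height. It is nef of degree one, and $\bar\xi^2=0$.

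We identify $u\in Y(\Qb)$ with the class of $u$ minus a cusp in $J_Y(\Qb)\otimes\R$. By the Manin--Drinfeld theorem the choice of cusp does not matter. Let $\pair{\cdot,\cdot}$ be the N\'eron--Tate pairing, normalised as minus the arithmetic intersection pairing, and put $|u|^2=\pair{u,u}$.

For $Z\in\End(J_Y)\otimes\R$, let $\Tr Z$ be its trace on $H^1(Y)$ and $\|Z\|$ its operator norm for the Hodge inner product. Pulling back the canonically metrised Poincar\'e bundle gives an adelic line bundle $\bar P_Z$ on $Y\times Y$ with height function $\pair{Zu,u'}$. Its restriction $\bar Q_Z$ to the diagonal has degree $\Tr Z$. We put
\[ \bar L=\bar Q_1,\qquad\bar H=\bar\xi+\bar L. \]
A subscript $i\in\{1,2\}$ on $\bar\xi$, $\bar L$ or $\bar H$ denotes pull-back to $Y\times Y$ by the $i$-th projection $\mathrm{pr}_i$. A linear combination of bundles $\mathrm{pr}_i^*\bar Q_Z$ and $\bar P_Z$ is nef if the corresponding Hermitian form on the tangent space of $J_Y^2$ is positive semi-definite.

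\begin{lemma}\label{lem:selfint}
We have $\bar H^2\ll\mu^2$, and infinitely many $u\in Y(\Qb)$ satisfy $h_{\bar H}(u)\ll\mu^2$.
\end{lemma}
\begin{proof}
The cusps have height zero for $\bar L$, so $\mu\,\bar\xi\cdot\bar L=\sum_v\int\log^+|j|_v\,c_1(\bar L)_v$. At a finite place, the Tate curve shows that $\{|j|>1\}$ is a disjoint union of open discs, so it carries no curvature.

At an infinite place, $c_1(\bar L)$ is a constant multiple of the sum of $|\alpha|^2$ over an orthonormal basis of holomorphic differentials $\alpha$. At a cusp of width $w\leq\mu$, the Fourier expansion shows that the mass of $|\alpha|^2$ above $\operatorname{Im}\tau=1+s$ is at most $e^{-4\pi s/w}$ times its mass above $\operatorname{Im}\tau=1$. Hence $\int\log^+|j|\,|\alpha|^2\ll\mu$, and $\bar\xi\cdot\bar L\ll\mu$.

The Hodge index theorem gives $(\bar L-2g_Y\bar\xi)^2\leq0$, so $\bar L^2\ll\mu^2$. This proves the first claim. The second follows from Zhang's inequality \cite{Zha}, which bounds the essential minimum of the nef bundle $\bar H$ by $\bar H^2/\deg H$.
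\end{proof}

\begin{lemma}\label{lem:discs}
Let $u\in Y(\Qb)$ with $j(u)\neq0,1728,\infty$. There are radii $R_v(u)\leq1$ such that the local inverse of $j$ at $u$ is analytic on $|j-j(u)|_v<R_v(u)$ for every place $v$, and $\sum_v\log R_v(u)^{-1}\ll h(u)+\mu$.
\end{lemma}
\begin{proof}
The map $j$ is unramified over the open disc of radius $R=\min(1,|j(u)|_v,|j(u)-1728|_v)$. At an infinite place we take $R_v=R$. Let $v\mid p$. By the theorem of Dwork and Robba (\cite[Theorem~3.1]{DR}, see also \cite{DP}), an algebraic function of degree at most $\mu$ whose branches are analytic at every point of an open disc of radius $R$ has radius of convergence at least $R$ if $p>\mu$, and at least $R/(2\mu)$ if $p\leq\mu$. Apply this to generators of the ring of functions on $Y$ with poles only at the cusps, and sum over $v$.
\end{proof}

\begin{lemma}[Mumford's inequality]\label{lem:mumford}
Let $Y=X_0(M)$ with $M$ as in Setup~\ref{setup}. Then distinct non-cuspidal points $u,u'\in Y(\Qb)$ satisfy $\pair{u,u'}\leq(h(u)+h(u'))/\mu+O(\log M)$.
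\end{lemma}
Apart from the uniformity in $M$ this goes back to \cite{Mum}. It is proved in Appendix~\ref{app}.

\subsection{Isogenies and ranks}
\begin{theorem}[{Gaudron--R\'emond \cite[Th\'eor\`eme~1.4]{GR}}]\label{thm:isogeny}
If a non-CM elliptic curve $E$ over a number field of degree $d$ has a rational cyclic isogeny of degree $N$, then $N\ll d^2\bigl(h(j(E))+\log2d\bigr)^2$.
\end{theorem}

\begin{theorem}[{Gross--Zagier, Kolyvagin--Logachev; see \cite[Appendix~B]{DL}}]\label{thm:GZKL}
If $f\in\cF$ is a newform of level $M$ with $L'(f,1)\neq0$, then $e_f(J(\Q)\otimes\R)$ has dimension one.
\end{theorem}

\section{Nef classes have almost non-negative height}\label{sec:nef}
The goal of this section is to turn geometric positivity on $Y\times Y$ into a height inequality that holds at every point, not only on a Zariski open set. We keep the notation of \S\ref{subsec:heights} and put $\hh(u)=1+h(u)+|u|^2$. Throughout, $u$ and $u'$ are points with $j\neq0,1728,\infty$.

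\begin{proposition}\label{prop:nef}
Let $r\geq1$ be an integer and let
\[ \bar V=r\,\mathrm{pr}_1^*(a_1\bar\xi+\bar Q_{Z_1})+r^{-1}a_2\,\bar\xi_2-\bar P_Z, \]
where $a_2\geq0$ and $|a_1|,a_2,\|Z_1\|,\|Z\|\leq B$. Assume that the underlying class $V$ on $Y\times Y$ is nef. If $\hh(u')\leq r^2\hh(u)$, then
\[ h_{\bar V}(u,u')\geq-Br\mu^{O(1)}\hh(u)^{4/5}. \]
\end{proposition}
\begin{proof}
We may assume $B=1$. Put $\sigma=(u,u')$, $\hh=\hh(u)$, $\theta=\hh^{-1/5}$ and
\[ \bar U=\bar V+\theta(r\bar L_1+r^{-1}\bar L_2). \]
Since $\deg L=2g_Y>1$, the class $U-\theta(r\xi_1+r^{-1}\xi_2)$ is ample. This is an open condition, so after an arbitrarily small perturbation we may treat all coefficients as rational. We bound $\avol(\bar U(t))$ for large $t$ from both sides.

\emph{Lower bound.} Let $\bar R=r(\bar\xi_1+2\theta^{-1}\bar L_1)$ and $\bar S=\bar U+\bar R$. By the criterion of \S\ref{subsec:heights}, the bundles
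\[ \bar R,\qquad\bar S,\qquad2r\theta^{-1}\bar H_1-\bar R,\qquad5r\theta^{-1}\bar H_1+2r^{-1}\bar H_2-\bar S \]
are nef. As $\bar H_1^3=0$ and $\bar H_1^2\bar H_2=\bar H_1\bar H_2^2=\bar H^2\deg H$, Lemma~\ref{lem:selfint} gives $\bar S^2\bar R\ll r\theta^{-2}\mu^3$. Geometrically $R^2=0$, so $S^2-2S\cdot R=U^2$. Theorem~\ref{thm:volumes}(1), applied to $\bar S(t)$ and $\bar R$, therefore gives for all $t\geq0$
\begin{equation}\label{eq:lower}
\avol(\bar U(t))\geq3tU^2-O(r\theta^{-2}\mu^3).
\end{equation}

\emph{Small sections vanish at $\sigma$.} Use the local coordinates $z_1=j-j(u)$ on the first factor and $z_2=j-j(u')$ on the second, with weights $1$ and $r^2$. Let $s$ be one of the sections spanning $U^t_m$, and suppose that its weighted order at $\sigma$ is less than $m\theta r$. Choose a monomial $z_1^iz_2^{i'}$ of least weight occurring in $s$. Its coefficient is a well defined non-zero element of the fibre of $mU$ at $\sigma$.

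At each place consider the bidisc around $\sigma$ given by Lemma~\ref{lem:discs}, with the radii halved at the infinite places. At a finite place, $\bar U$ has a frame of constant norm on this bidisc, since $\log^+|j|$ is constant on each disc. At an infinite place it has a frame whose log norm varies by $O(r)$. Indeed, $\log^+|j|$ varies by $O(1)$. The canonical metrics are given, in a suitable frame, by Hermitian forms in the Abel--Jacobi integrals based at $\sigma$. And on half of an embedded disc, the integral of a holomorphic differential of norm one is $O(1)$.

We bound the coefficient by Cauchy's inequality at every place and sum. This gives
\[ mt\leq m\,h_{\bar U}(\sigma)+O\bigl(i(\hh+\mu)+i'(r^2\hh+\mu)+mr\bigr). \]
Since $i+r^2i'<m\theta r$ and $h_{\bar U}(\sigma)\leq h_{\bar V}(\sigma)+2\theta r\hh$, we obtain $t\leq t_0$, where
\[ t_0=h_{\bar V}(\sigma)+C\theta r\mu\hh \]
for an absolute constant $C$. So for $t>t_0$, every element of $U^t_m$ lies in $\mathcal I^{\lfloor m\theta/r\rfloor}$, where $\mathcal I=(z_1^{r^2},z_2)$ is an ideal supported at $\sigma$.

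\emph{Upper bound.} Let $\cE$ be the exceptional Cartier divisor of the blow-up of $\mathcal I$, so that $\cE^2=-r^2$. Let $F_1=\{u\}\times Y$ and $F_2=Y\times\{u'\}$. The sheaf $\mathcal I(r^2F_1+F_2)$ is a quotient of $\mathcal O(F_2)\oplus\mathcal O(r^2F_1)$, so $r^2\xi_1+\xi_2-\cE$ is nef. Hence $U-(\theta/r)\cE$ is nef, and its volume is its self-intersection $U^2-\theta^2$. Thus $\vol(U^t_\bullet)\leq U^2-\theta^2$ for $t>t_0$.

By Lemma~\ref{lem:selfint}, there is a $t_1\geq0$ with $t_1\ll r\mu^2$ such that the points with $h_{\bar U}\leq t_1$ are Zariski dense. By the product formula, $U^t_m=0$ for $t>t_1$ and $m>0$. We may assume $t_0<0$, as otherwise we are done. Theorem~\ref{thm:volumes}(2) then gives, for $t>-t_0$,
\[ \avol(\bar U(t))\leq3(t+t_1)U^2+3\theta^2t_0. \]
The class $P_Z$ is orthogonal to both fibres, so $P_Z^2\leq0$ and $U^2\ll\mu^2$. Comparison with \eqref{eq:lower} yields $-t_0\ll r\theta^{-4}\mu^4$. Since $\theta^{-4}=\theta\hh=\hh^{4/5}$, the proposition follows.
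\end{proof}

\begin{corollary}\label{cor:neron}
We have $\hh(u)\ll h(u)+\mu^{O(1)}$. Moreover, for every $Z\in\End(J_Y)\otimes\R$,
\[ \pair{Zu,u}=\frac{\Tr Z}{\mu}\,h(u)+O\bigl(\|Z\|\mu^{O(1)}(1+h(u))^{4/5}\bigr). \]
\end{corollary}
\begin{proof}
The classes $\pm\mathrm{pr}_1^*(Q_Z-(\Tr Z)\xi)$ are numerically trivial, hence nef. Proposition~\ref{prop:nef} with $r=1$ and $u'=u$ gives the formula with $\hh(u)$ in place of $1+h(u)$. The case $Z=1$ shows $\hh(u)\leq1+2h(u)+\mu^{O(1)}\hh(u)^{4/5}$. This gives the first claim, and with it the second.
\end{proof}

\section{Correspondences of small degree on $X_0(M)^*$ are Hecke curves}\label{sec:hecke}
We return to Setup~\ref{setup}. Let $C\subset X\times X$ be an irreducible curve over $\Qb$ that is not a fibre. Let $n_1,n_2$ be the degrees of its projections and $c_C\in\R^{\cF}$ the induced endomorphism. Then $C^2=2n_1n_2-2\|c_C\|_2^2$. Adjunction and the Riemann--Hurwitz formula give $C^2+(2g-2)(n_1+n_2)\geq(2g-2)\max(n_1,n_2)$. Therefore
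\begin{equation}\label{eq:adjunction}
\|c_C\|_2^2\leq n_1n_2+g\min(n_1,n_2).
\end{equation}
This is strong enough for us when the degrees are comparable to $g$ or larger. The next proposition deals with the other curves.

\begin{proposition}\label{prop:hecke}
If $\min(n_1,n_2)<g/200$, then $C$ is a Hecke curve.
\end{proposition}
\begin{proof}
We may assume $n_1\leq n_2$. Put $T=C_2$, and view $C$ and $T$ as maps on divisors.

\emph{$C$ commutes with $T$.} By \cite{Abr}, the gonality of $X_0(M)$ is at least $\frac7{800}\prod_{p\mid M}(p+1)$. So the gonality of $X$ is at least $7\iota/800\geq g/20$. As $\End(J_{\Qb})$ is commutative, for any $x,x'\in X$ the effective divisors $TC(x)+CT(x')$ and $CT(x)+TC(x')$ are linearly equivalent. Their degree is at most $8n_1<g/20$, so they are equal. Taking $x'$ general gives $TC(x)=CT(x)$.

\emph{$C$ preserves the hyperbolic measure.} Let $\nu$ be the hyperbolic area form on $X$, and write $C^*\nu=\rho\nu$. The function $\rho\geq0$ is integrable, with mean $n_2$. From $T^*\nu=D_2\nu$ we get $T\rho=D_2\rho$. By concavity $T\sqrt\rho\leq D_2\sqrt\rho$, and both sides have the same integral. So equality holds almost everywhere, and by strict concavity $\rho$ takes the value $\rho(x)$ at all points of $T(x)$. The lift of $\rho$ to the upper half plane is thus invariant under the group generated by the double coset defining $T$. This group contains the lattice uniformising $X$ with infinite index, so it is dense in $\mathrm{PSL}_2(\R)$. Hence $\rho=n_2$.

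\emph{The branches of $C$ are isometries.} Near a general point, let $\beta_1,\dots,\beta_{n_1}$ be the holomorphic branches of $C$, and write $\beta_i^*\nu=\rho_i\nu$. Each $\rho_i\nu$ has curvature $-1$, which means $\Delta\log\rho_i=2(\rho_i-1)$ for the hyperbolic Laplacian $\Delta$. Since $\Delta\rho_i\geq\rho_i\Delta\log\rho_i$ and $\sum\rho_i=n_2$ is constant, we find $\sum\rho_i(\rho_i-1)\leq0$. Therefore
\[ \sum_i(\rho_i-1)^2=\sum_i\rho_i(\rho_i-1)-(n_2-n_1)\leq0. \]
So $\beta_1$ lifts to an element $\alpha\in\mathrm{PSL}_2(\R)$, and by analytic continuation $C$ contains the image of the graph of $\alpha$. As $C$ has finite degrees, $\alpha$ lies in the commensurator $\mathrm{PGL}_2^+(\Q)$ of $\Gamma_0(M)$.
\end{proof}

\section{The relation between N\'eron--Tate pairings and isogenies}\label{sec:pairing}
We embed $X$ in $J$ using its unique cusp, and put $\pair{x,y}_f=\pair{e_fx,y}$ and $\eta(x)=|x|^2/g$. For exceptional points $x,y\in X(\Qb)$, define $\phi_f(x,y)=\phi_f(n)$ if $(x,y)\in C_n$, and $\phi_f(x,y)=0$ if $x$ and $y$ are not isogenous.

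\begin{theorem}\label{thm:pairing}
There is an absolute constant $A$ with the following property. Let $x,y\in X(\Qb)$ be exceptional points such that $h(u)\geq M^A$ for all $u\in X_0(M)(\Qb)$ above $x$ or $y$. Then
\[ \sum_{f\in\cF}\left|\frac{\pair{x,y}_f}{\sqrt{\eta(x)\eta(y)}}-\phi_f(x,y)\right|\ll\sqrt g. \]
\end{theorem}
\begin{proof}
None of the exponents $O(1)$ below depends on $A$, which we take large in terms of them. Corollary~\ref{cor:neron} for $Y=X_0(M)$ and $Z=\pi^*\pi_*$ shows that, for any exceptional point $x'$ and any $u$ above it,
\begin{equation}\label{eq:eta}
\eta(x')=2h(u)/\iota+O\bigl(M^{O(1)}(1+h(u))^{4/5}\bigr).
\end{equation}

\emph{Case 1: $(x,y)\in C_n$ with $D_n\leq g$.} Let $\alpha\in\mathrm{GL}_2^+(\Q)$ define $C_n$, and let $Y$ be the modular curve of $\Gamma_0(M)\cap\alpha^{-1}\Gamma_0(M)\alpha$. It has $\mu\leq M^{O(1)}$. It comes with two maps $\pi_1,\pi_2\colon Y\to X$ of the same degree $D$, which send cusps to the cusp and together parametrise $C_n$. Write $(x,y)=(\pi_1u,\pi_2u)$, so that $h(u)\geq M^A$.

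The endomorphism $\pi_b^*e_f\pi_{a*}$ of $J_Y$ has norm at most $D$. Its trace is $2D$ if $a=b$ and $2D\phi_f(n)$ otherwise. With $\kappa=2Dh(u)/\mu$, Corollary~\ref{cor:neron} gives
\[ \eta(x)=\kappa(1+O(M^{-1})),\quad\eta(y)=\kappa(1+O(M^{-1})),\quad\pair{x,y}_f=\kappa(\phi_f(n)+O(M^{-1})), \]
with implied constants at most $1$. This proves the theorem in this case, and also shows that $\eta(y)\ll\eta(x)$.

\emph{Case 2: $(x,y)$ lies on no $C_n$ with $D_n\leq g$.} By \eqref{eq:adjunction} and Cauchy--Schwarz, $\sum_f|\phi_f(x,y)|\leq\sqrt{2g}$. Let $z\in\{\pm1\}^{\cF}$ be the vector of signs of the numbers $\pair{x,y}_f$. It suffices to show that $\pair{zx,y}\ll\sqrt{g\,\eta(x)\eta(y)}$.

Choose $u,u'\in X_0(M)$ above $x,y$. By symmetry we may assume $\hh(u)\leq\hh(u')$. Put
\[ r=\left\lceil\sqrt{\hh(u')/\hh(u)}\,\right\rceil,\qquad\lambda=15\sqrt g. \]
Then $r^2\asymp\eta(y)/\eta(x)$, by Corollary~\ref{cor:neron} and \eqref{eq:eta}. Let $Z$ be the point nearest to $z$ in the polyhedron
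\[ \{Z\in\R^{\cF}:\ 2(Z,c_n)\leq\lambda rD_n\text{ for all $n$ with }D_n\leq g\}. \]
Then $z=Z+\sum b_nc_n$ with $b_n\geq0$, where only constraints that are equalities at $Z$ occur. Expanding $\|z\|_2^2$ gives
\begin{equation}\label{eq:projection}
g=\|Z\|_2^2+\lambda r\sum b_nD_n+\|z-Z\|_2^2.
\end{equation}

\emph{The contribution of $Z$.} Let $F_1,F_2$ be the fibre classes on $X\times X$, and let $P_Z$ be the pull-back of the Poincar\'e bundle as before. We claim that $V=\lambda(rF_1+r^{-1}F_2)-P_Z$ is nef. It is positive on fibres. For any other irreducible curve $C$ we have
\[ V\cdot C=\lambda(rn_1+r^{-1}n_2)-2(Z,c_C). \]
If $\min(n_1,n_2)<g/200$, this is non-negative by Proposition~\ref{prop:hecke} and the choice of $Z$. Otherwise \eqref{eq:adjunction} gives $\|c_C\|_2\leq15\sqrt{n_1n_2}$, so $V\cdot C\geq2\sqrt{n_1n_2}\,(\lambda-15\|Z\|_2)$. This is non-negative by \eqref{eq:projection}, which proves the claim.

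The pull-back of $V$ to $X_0(M)^2$ is numerically equivalent to $2^{\omega(M)}\lambda(r\xi_1+r^{-1}\xi_2)-P_{\pi^*Z\pi_*}$. Proposition~\ref{prop:nef} and \eqref{eq:eta} now give
\[ \pair{Zx,y}\leq\frac\lambda\iota\bigl(rh(u)+r^{-1}h(u')\bigr)+rM^{O(1)}h(u)^{4/5}\ll\sqrt{g\,\eta(x)\eta(y)}. \]

\emph{The contribution of the Hecke curves.} Let $D_n\leq g$ and let $x'$ be a point of $C_n(x)$. Then $x'\neq y$ by assumption, and $\eta(x')\ll\eta(x)$ by Case~1. For $u''$ above $x'$, Lemma~\ref{lem:mumford} and \eqref{eq:eta} give
\[ \pair{x',y}=\sum_{w\in W_M}\pair{u'',wu'}\ll\eta(x')+\eta(y)+M^{O(1)}\ll\eta(y), \]
where only the upper bound is asserted. So $\pair{c_nx,y}\leq O(D_n\eta(y))$. Since $b_n\geq0$, equation \eqref{eq:projection} shows that
\[ \sum_nb_n\pair{c_nx,y}\leq O\Bigl(\frac{g\,\eta(y)}{\lambda r}\Bigr)=O\Bigl(\sqrt{g\,\eta(x)\eta(y)}\Bigr). \]
Adding the two contributions finishes the proof.
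\end{proof}

\section{Counting newforms of analytic rank one}\label{sec:rank}
Let $\cF_1$ be the set of weight two newforms $f$ of level $M$ that are fixed by $W_M$ and satisfy $L'(f,1)\neq0$. A standard comparison of moments gives all that we need.

\begin{proposition}\label{prop:rank}
For sufficiently large squarefree $M$ we have $\#\cF_1\gg M^{1-\eps}$.
\end{proposition}
\begin{proof}
Put $\lambda_f(n)=a_n(f)/\sqrt n$. By \cite[Corollary~2.10]{ILS} there are weights $\alpha_f>0$ such that, for $\gcd(m,M)=1$ and $\gcd(n,M^2)\mid M$,
\begin{equation}\label{eq:petersson}
\sum_f\alpha_f\lambda_f(m)\lambda_f(n)=\frac{\varphi(M)}{12}\delta_{mn}+O\Bigl(\frac{(mn)^{1/4}(mnM)^\eps}{\gcd(n,M)^{1/2}}\Bigr).
\end{equation}
Here $f$ runs over all weight two newforms of level $M$, and $\varphi$ is Euler's function. Up to Euler factors at $M$ and a constant, $\alpha_f$ is $L(\operatorname{Sym}^2f,1)^{-1}$, so $\alpha_f\ll M^\eps$ by \cite{HL}.

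If $f$ is fixed by $W_M$, then it has root number $-1$, and $a_p(f)=-1$ for $p\mid M$. With $E_1(t)=\int_1^\infty e^{-ts}ds/s$ we have $L'(f,1)=2\sum_na_n(f)E_1(2\pi n/\sqrt M)/n$. So $L'(f,1)=\Lambda_f$, where for every newform we define
\[ \Lambda_f=\sum_{\gcd(n,M)=1}b_n\lambda_f(n),\qquad b_n=\frac2{\sqrt n}\sum_{l\mid M^\infty}\frac{(-1)^{\Omega(l)}}l\,E_1\Bigl(\frac{2\pi ln}{\sqrt M}\Bigr), \]
and $\Omega(l)$ counts prime factors with multiplicity. We have $b_n\ll M^\eps n^{-1/2}e^{-n/\sqrt M}$. From $E_1(t)=-\log t-\gamma+O(\sqrt t)$ we get, for large $M$,
\[ b_1=\prod_{p\mid M}\Bigl(1+\frac1p\Bigr)^{-1}\Bigl(\log M+2\sum_{p\mid M}\frac{\log p}{p+1}+O(1)\Bigr)+O(M^{-1/4+\eps})\gg1. \]
The indicator function of the newforms fixed by $W_M$ is $2^{-\omega(M)}\sum_{d\mid M}(-1)^{\omega(d)}\sqrt d\,\lambda_f(d)$. So \eqref{eq:petersson} gives
\[ \sum_{f\in\cF_1}\alpha_f\Lambda_f=\frac{\varphi(M)\,b_1}{12\cdot2^{\omega(M)}}+O(M^{5/8+\eps})\gg M^{1-\eps},\qquad\sum_f\alpha_f\Lambda_f^2\ll M^{1+\eps}. \]
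The proposition follows by Cauchy--Schwarz.
\end{proof}

\section{The uniqueness of exceptional points}\label{sec:proof}
Let $M$ divide $N$ and $N'$, and let $\omega(N),\omega(N')\leq k$. For an exceptional point $x=\prod F_p$ of $X_0(N)^*$, let $\cD(x)\subset X(\Qb)$ be the set of the $2^{\omega(N/M)}$ cubes obtained by replacing each edge $F_p$ with $p\mid N/M$ by one of its endpoints. It is the image in $X$ of the fibre of $X_0(N)\to X_0(N)^*$ above $x$, so its formation commutes with Galois conjugation. For exceptional points $x$ and $y$ of levels $N$ and $N'$, put
\[ \Phi_f(x,y)=\sum_{x'\in\cD(x)}\sum_{y'\in\cD(y)}\phi_f(x',y'). \]

\begin{lemma}\label{lem:gram}
Let $f\in\cF$ be a newform of level $M$, and suppose $(N,x)\neq(N',y)$. Then the smallest eigenvalue of
\[ \begin{pmatrix}\Phi_f(x,x)&\Phi_f(x,y)\\ \Phi_f(x,y)&\Phi_f(y,y)\end{pmatrix} \]
is $\gg9^{-k}$.
\end{lemma}
\begin{proof}
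By \eqref{eq:spherical}, $\Phi_f(x,x)=\prod_{p\mid N/M}(2+2\phi_f(p))\geq9^{-k}$, and likewise for $y$. So it suffices to bound $|\Phi_f(x,y)|/\sqrt{\Phi_f(x,x)\Phi_f(y,y)}$ by an absolute constant less than $1$. If $x$ and $y$ are not isogenous, this ratio is $0$.

Otherwise write $x=\prod F_p$ and $y=\prod F_p'$. The ratio is then a product of local factors. For $p\mid M$ the factor is $p^{-\dist(F_p,F_p')}$. For $p\nmid M$, represent the vertices of $\mathcal T_p$ by unit vectors in a Hilbert space with inner products $\phi_f(p^{\dist(v,v')})$, and an edge by the sum of its endpoints. The factor is then $\cos\vartheta$, where $\vartheta\in[0,\pi/2]$ is the angle between the lines spanned by $F_p$ and $F'_p$. All factors are at most $1$.

There is a prime $p$ with $F_p\neq F_p'$. If $p\mid M$, its factor is at most $1/2$. If $p\nmid M$, choose a geodesic line containing both faces. Put $G_0=F_p$ and $G_1=F_p'$, and let $G_{i+1}$ be the reflection of $G_{i-1}$ in the midpoint of $G_i$ along this line. Consecutive faces make the angle $\vartheta$, while $\dist(G_0,G_{60})\geq30$. By \eqref{eq:spherical}, the cosine of the angle between $G_0$ and $G_{60}$ is at most $9\cdot4\cdot30\cdot2^{-29/2}<1/2$. The triangle inequality for angles gives $60\vartheta\geq\pi/3$.
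\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
Put $d=2^k\delta\geq2$. Taking $c$ large ensures that $M$ is large enough for Proposition~\ref{prop:rank}, and in particular that $g\geq2$. Suppose that the conclusion fails.

Let $\cD_x$ be the union of the sets $\cD(x^\tau)$ over the Galois conjugates $x^\tau$ of $x$, and define $\cD_y$ in the same way. These sets are Galois stable and have at most $d$ elements. Each elliptic curve attached to a point of $\cD_x$ can be defined, together with a cyclic $N$-isogeny, over a field of degree at most $d$. Since $N\geq M^c\geq d^{c^2}$, Theorem~\ref{thm:isogeny} shows for large $c$ that its $j$-invariant has height at least $N^{1/3}\geq M^A$. The same holds for $\cD_y$. So Theorem~\ref{thm:pairing} applies to every pair of points of $\cD_x\cup\cD_y$.

As $\eta$ is Galois invariant, the vectors
\[ \mathbf x=\sum_{x'\in\cD_x}\frac{x'}{\sqrt{\eta(x')}},\qquad\mathbf y=\sum_{y'\in\cD_y}\frac{y'}{\sqrt{\eta(y')}} \]
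lie in $J(\Q)\otimes\R$. Let $\Gamma_f$ be the Gram matrix of $e_f\mathbf x$ and $e_f\mathbf y$. Let $\Psi_f$ be the matrix obtained from it by replacing each term $\pair{x',y'}_f/\sqrt{\eta(x')\eta(y')}$ with $\phi_f(x',y')$. Theorem~\ref{thm:pairing} gives
\begin{equation}\label{eq:compare}
\sum_{f\in\cF}\|\Gamma_f-\Psi_f\|\ll d^2\sqrt g.
\end{equation}

We compute $\Psi_f$ using primitivity. If no conjugate of $y$ is isogenous to $x$, then $\Psi_f$ is diagonal, with entries $\deg(x)\Phi_f(x,x)$ and $\deg(y)\Phi_f(y,y)$. Otherwise we may assume that $y$ is isogenous to $x$. The Galois stabilisers of $x$ and $y$ then both equal that of their isogeny class, and $\Psi_f$ is $\deg(x)$ times the matrix of Lemma~\ref{lem:gram}. In both cases, for $f\in\cF_1$ the smallest eigenvalue of $\Psi_f$ is $\gg9^{-k}$.

On the other hand, $\Gamma_f$ is singular for $f\in\cF_1$, by Theorem~\ref{thm:GZKL}. So $\|\Gamma_f-\Psi_f\|\gg9^{-k}$ for these $f$. From Proposition~\ref{prop:rank} and \eqref{eq:compare} we obtain
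\[ M^{3/4}\ll\#\cF_1\ll9^kd^2\sqrt g\leq d^6\sqrt M. \]
Thus $M\ll d^{24}$, which contradicts $M\geq d^c$ when $c$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Let $k=\omega(N)$ and $0<\eps\leq1/c$. Let $M_\eps(N)$ be the product of the $\lfloor\eps k\rfloor$ smallest prime factors of $N$. If $k$ is large in terms of $\eps$, then
\begin{equation}\label{eq:divisor}
2^{ck}\leq\lfloor\eps k\rfloor!\leq M_\eps(N)\leq N^\eps.
\end{equation}
Apply Theorem~\ref{thm:main3} with $N'=N$, $\delta=1$ and $M=M_{1/c}(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
By (U), for each $k$ only finitely many squarefree levels with at most $k$ prime factors have an exceptional rational point. Together with Theorem~\ref{thm:main1} this gives (1).

For (3), we may assume $\eps\leq1/c$, and it suffices to count the levels for which \eqref{eq:divisor} holds. By Theorem~\ref{thm:main3}, such a level with an exceptional rational point is determined by $\omega(N)$ and $M_\eps(N)$. So at most $T^\eps\log_2T$ of them lie below $T$.

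For (2), there is one cusp, and by (1) and Faltings' theorem the number of exceptional rational points is bounded. It remains to count the rational CM points. Let $(E,G)$ represent one. The Galois group acts on its $W_N$-orbit through a quotient of $W_N$, so every $j(E/G[n])$ with $n\mid N$ lies in a multiquadratic field. The class groups of the corresponding orders are therefore killed by $2$. By Chowla's theorem \cite{Cho}, these $j$-invariants lie in a finite set that does not depend on $N$. Let $p_0$ exceed the conductors of all the orders involved.

For $p\mid N$ with $p>p_0$, the curves $E$ and $E/G[p]$ then have the same endomorphism ring. So $G[p]=E[\mathfrak p]$ for a prime $\mathfrak p\mid p$ of the CM field. The involution $w_p$ replaces $\mathfrak p$ by its conjugate and leaves the primes attached to the other $G[p']$ unchanged. Up to $W_N$ we may therefore prescribe all these primes in advance. The point is then determined by $E$ and the subgroups $G[p]$ with $p\leq p_0$, and for these there are boundedly many choices.
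\end{proof}

\appendix
\section{Green's functions on $X_0(M)$}\label{app}
\begin{proof}[Proof of Lemma \ref{lem:mumford}]
Let $\nu_v=c_1(\bar\xi)_v$. Let $g_v$ be the symmetric Green's function for $\nu_v$ on the analytic curve at $v$, tending to $+\infty$ along the diagonal and normalised by $\int g_v(u,\cdot)\,\nu_v=0$. The adelic divisor $\bar u=(u,g_v(u,\cdot))$ has the same curvature as $\bar\xi$. So the Faltings--Hriljac formula gives
\[ \pair{u,u'}=-(\bar u-\bar\xi)\cdot(\bar u'-\bar\xi)=\frac{h(u)+h(u')}\mu-\sum_vg_v(u,u'). \]
We need a lower bound for each $g_v$. It is superharmonic in each variable outside the support of $\nu_v$. By the minimum principle, it suffices to bound it when both arguments lie in that support.

At a finite place, $\nu_v$ is supported on the points corresponding to the components of the Deligne--Rapoport model. For $v\nmid M$ there is one such point, and $g_v\geq0$. For $v\mid p\mid M$ there are two, joined by an edge of length at most $12\log p$, see \cite[Theorem~3.3]{ADK}. The values of $g_v(u,\cdot)$ at these two points differ by at most this length and have weighted mean zero. Hence $g_v\geq-12\log p$.

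At an infinite place, $\nu_v$ is supported on $\{|j|=1\}$. Let $K_t$ be the hyperbolic heat kernel of $Y_0(M)$ and $a$ its area. The hyperbolic Green's function is $G=2\pi\int_0^\infty(K_t-1/a)\,dt$. On $\{|j|=1\}$ we have $K_1(u,u)\ll1$, since the heat kernel of $Y_0(M)$ is at most that of level one. Selberg's eigenvalue bound then gives $|K_t-1/a|\ll e^{-3t/16}$ there for $t\geq1$. As $K_t\geq0$, we find $G\geq-O(1)$ on the support of $\nu_v$. Finally,
\[ g_v(u,u')=G(u,u')-\psi(u)-\psi(u')+\int\psi\,\nu_v,\qquad\psi(u)=\int G(u,\cdot)\,\nu_v. \]
Since $\nu_v$ is pulled back from the $j$-line, $\mu\psi$ is the pull-back of the corresponding function of level one, which is bounded on $\{|j|=1\}$. So $g_v\geq-O(1)$. Summing over $v$ proves the lemma.
\end{proof}

\end{document}
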